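\documentclass{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{\textbf{#1}}\innercustomthm}
  {\endinnercustomthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\BS}{\mathrm{BS}}
\newcommand{\TF}{\text{-}\mathrm{TF}}
\newcommand{\TCF}{\text{-}\mathrm{TCF}}
\newcommand{\ACFA}{\mathrm{ACFA}}
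\newcommand{\Eq}{\mathrm{Eq}}
\newcommand{\Thec}{\mathrm{Th}^{\mathrm{ec}}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Stab}{\operatorname{Stab}}
\title{A Decidability Dichotomy for Fields with Group Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
  We prove that, for a finitely presented group \(G\), the theory of existentially closed fields with a \(G\)-action is decidable if \(G\) is finite or free, and is \(\Pi^1_1\)-complete in every other case.
  In the second case some of these fields interpret second-order arithmetic.
  In characteristic zero, every existentially closed field with two commuting automorphisms defines \(\Z\).
  We also settle the decision problem for difference equations over finitely presented non-amenable groups: their solvability in fields with a \(G\)-action is decidable if and only if \(G\) is free.
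  The main step converts the second homology of \(G\) into a cyclic field extension, and then uses this extension to define the orbits of the action.
\end{abstract}

\section{Introduction}

For a field with one automorphism, the basic decision problems have positive answers.
The existentially closed difference fields are the models of a decidable theory \(\ACFA\) \cite{Macintyre,CH}.
In particular, an algorithm tells whether a finite system of difference equations has a solution in some difference field.
Actions of a finite or a free group \(G\) also have a model companion, denoted by \(G\TCF\) \cite{Sjogren,HK,BHKK}.

Most later results have been negative.
Hrushovski showed that \(\Z^2\TCF\) does not exist; see \cite{Kikyo}.
Beyarslan and Kowalski excluded many more groups, and asked whether free groups are the only infinite finitely generated groups with a model companion \cite[Question~4.6]{BKRare}.
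Recently Yanagawa excluded every group containing a Baumslag--Solitar group \cite{Yanagawa}.

These theorems establish a failure of compactness, and they leave two questions open.
How complicated is the theory of the existentially closed \(G\)-fields when they do not form an elementary class?
Can one still decide whether a system of equations has a solution?
We answer the first question for all finitely presented groups.

\begin{customthm}{\ref{th:dichotomy}}
  Let \(G\) be finitely presented, and let \(p\) be a prime or zero.
  If \(G\) is finite or free, the theory of existentially closed \(G\)-fields of characteristic \(p\) is decidable.
  Otherwise it is \(\Pi^1_1\)-complete, and one of these fields interprets second-order arithmetic.
\end{customthm}

Thus no intermediate behaviour occurs.
Already for \(\Z^2\), the theory is as complicated as the theory of the existentially closed models of a recursive theory can be.
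We answer the second question for all finitely presented non-amenable groups.

\begin{customthm}{\ref{th:equations}}
  Let \(G\) be finitely presented and non-amenable.
  Solvability of finite systems of difference equations in \(G\)-fields is decidable if and only if \(G\) is free.
  If \(G\) has a non-abelian free subgroup, the same holds in each fixed characteristic.
\end{customthm}

For instance, the problem is decidable for a free group but undecidable for \(\mathrm{PSL}_2(\Z)\), which has a free subgroup of index six.
It is also undecidable for the fundamental group of a closed surface of genus two.

Finite presentation enters the undecidability proofs only to produce a module with non-zero second homology.
They therefore apply to finitely generated groups with torsion, such as free Burnside groups of large odd exponent.
They also yield Yanagawa's theorem, and the finitely presented case of the question of Beyarslan and Kowalski (Corollary~\ref{cor:noCompanion}).
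Two cases are not settled here.
We do not know whether solvability of equations is decidable for \(\Z^2\), and Theorem~\ref{th:equations} says nothing about amenable groups in general.
Nor do we treat non-free groups whose second homology vanishes on all modules of prime exponent; such groups cannot be finitely presented.

The proofs have three steps.
First, the second homology of \(G\) determines which primes divide the order of the absolute Galois group of an existentially closed \(G\)-field.
This supplies an element \(d\) which is not a \(q\)-th power, or its Artin--Schreier analogue.
Second, we attach cyclic covers to two tuples \(a\) and \(b\), twisting one of the covers by \(d\).
The covers and their translates are compatible exactly when \(a\) and \(b\) lie in different orbits.
Hence orbits are definable, which leads to arithmetic.
Third, we encode a counter machine in a system of linear difference equations, so that halting becomes a coincidence detected by such covers.

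Several ingredients have precedents.
Cyclic covers branched along an orbit underlie Hrushovski's argument, its variant by Chatzidakis (recalled in \cite[Section~3]{BKPAC}), and the construction in \cite{Yanagawa}.
A non-trivial coset of powers serves as an obstruction in \cite[Section~4]{BKPAC}, and pseudo-existentially closed difference fields are shown not to form an elementary class in \cite{BKMelnikov}.
Section~\ref{sec:galois} extends the Frattini arguments of \cite{Sjogren,BKTorsion,BKRare}.
Theorem~\ref{th:dichotomy} parallels the appearance of second-order arithmetic in existentially closed groups and division rings \cite{HW}, and the encoding of counter machines in modules is familiar from \cite{Kharlampovich}.
Pogudin, Scanlon and Wibmer proved undecidability results for difference equations in rings of sequences \cite{PSW}.
Those results do not transfer to fields: some of them concern a single automorphism, where the problem for fields is decidable.

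Section~\ref{sec:preliminaries} fixes notation and collects standard facts.
Sections~\ref{sec:galois} and~\ref{sec:orbits} carry out the first two steps, and Section~\ref{sec:arithmetic} interprets arithmetic.
Section~\ref{sec:equations} treats equations.
Section~\ref{sec:fp} proves the two main theorems and gives examples.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Fields with group actions and decision problems}

A \emph{\(G\)-field} is a field with an action of \(G\) by automorphisms, not necessarily faithful.
We view it as a structure in the ring language with a function symbol for each element of \(G\), and write \(G\TF\) for the theory of \(G\)-fields.
A \(G\)-field \(K\) is \emph{existentially closed} (e.c.) if every existential formula over \(K\) which holds in a \(G\)-field extension holds in \(K\).
Every \(G\)-field has an e.c. extension, and every \(G\)-field extension of an e.c. field \(K\) embeds over \(K\) in an elementary extension of \(K\).
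The model companion \(G\TCF\) exists exactly when the e.c. \(G\)-fields form an elementary class.

Throughout, \(p\) is a prime or zero, and \(\F\) is the prime field of characteristic \(p\).
In statements about algorithms, \(G\) is finitely generated and we keep only the symbols for a finite symmetric generating set.
We consider the following sets of sentences.
\begin{itemize}
  \item \(\Thec_p(G)\) consists of the sentences true in all e.c. \(G\)-fields of characteristic \(p\).
  \item \(\Eq_p(G)\) consists of the existential sentences true in some \(G\)-field of characteristic \(p\), and \(\Eq(G):=\bigcup_p\Eq_p(G)\).
\end{itemize}
An inequation \(f\neq0\) can be replaced by \(fw=1\) with a new unknown \(w\).
So deciding \(\Eq(G)\) is the same as deciding solvability of finite systems of polynomial difference equations with integer coefficients.

\subsection{Regular extensions and cyclic covers}

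Recall that \(L/F\) is \emph{regular} if \(L\otimes_F\overline F\) is a domain, and that a tower of regular extensions is regular.
The following construction is due to Hrushovski; see the proof of \cite[Proposition~2.2]{BKTorsion} or \cite[Lemma~2.2]{Yanagawa}.

\begin{fact}\label{fact:induction}
  Let \(K\) be a \(G\)-field and let \(H\leq G\).
  Every regular \(H\)-field extension \(L/K\) embeds over \(K\), as an \(H\)-field, in a \(G\)-field extension of \(K\).
  In particular, if \(K\) is an e.c. \(G\)-field, then \(K\) is existentially closed in \(L\) as an \(H\)-field.
\end{fact}

Given a prime \(q\), we treat Kummer and Artin--Schreier theory together.
For a field \(F\) of characteristic \(p\), put
\[
  \begin{array}{lll}
    \Phi(y):=y^q,   & (\A(F),\star):=(F^\times,\cdot) & \text{if } q\neq p, \\
    \Phi(y):=y^q-y, & (\A(F),\star):=(F,+)            & \text{if } q=p.
  \end{array}
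\]
Thus \(\Phi\) is an endomorphism of \(\A(F)\) whose cokernel is an \(\F_q\)-vector space.
For \(x=(x_0,\ldots,x_n)\) and \(u\in F^n\), write
\[
  \ell_u(x):=x_0+u_1x_1+\cdots+u_nx_n.
\]

\begin{lemma}\label{lem:covers}
  Let \(x\) be a finite tuple of indeterminates, and let \(w_i\in\A(F(x))\), \(i\in I\), have linearly independent classes in the cokernel of \(\Phi\) on \(\A(\overline F(x))\).
  Then
  \[
    L:=F(x)[Y_i:i\in I]/\langle\Phi(Y_i)-w_i:i\in I\rangle
  \]
  is a field, regular over \(F\).
  The hypothesis holds if \(I\subseteq F^n\) and \(w_u=e_u\star\ell_u(x)^{-1}\), with arbitrary \(e_u\in\A(F)\).
\end{lemma}

\begin{proof}
  By Kummer or Artin--Schreier theory, adjoining roots of \(k\) of these polynomials to \(\overline F(x)\) gives an extension of degree \(q^k\).
  Since \(F(x)\otimes_F\overline F=\overline F(x)\), it follows that \(L\otimes_F\overline F\) is a field.
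  So \(L\) is a domain integral over \(F(x)\), hence a field, and \(L/F\) is regular.

  For the last assertion, take a combination of the \(w_u\) with coefficients in \(\{0,\ldots,q-1\}\), in which some \(w_u\) has a non-zero coefficient.
  Its order along the hyperplane \(\ell_u=0\) is negative and prime to \(q\).
  A negative order of an element of \(\Phi(\overline F(x))\) is divisible by \(q\).
\end{proof}

\subsection{Homological primes}

\begin{definition}
  Let \(\cP(G)\) be the set of primes \(q\) such that \(H_2(G,M)\neq0\) for some \(\F_q[G]\)-module \(M\).
\end{definition}

\begin{lemma}\label{lem:primes}
  If \(G\) has a finitely presented subgroup which is not free, then \(\cP(G)\neq\emptyset\).
\end{lemma}

\begin{proof}
  By Shapiro's lemma, \(\cP(H)\subseteq\cP(G)\) for \(H\leq G\).
  Since \(H_2(C_q,\F_q)\neq0\), we may assume that \(G\) is torsion-free.
  Let \(H\leq G\) be finitely presented, and suppose that some prime \(q\) is not in \(\cP(H)\).
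  Then the augmentation ideal of \(\F_q[H]\) is flat.
  It is also finitely presented, hence projective, so \(H\) has cohomological dimension at most one over \(\F_q\).
  By Dunwoody's theorem \cite{Dunwoody}, such a group acts on a tree with finite vertex stabilizers.
  Being torsion-free, \(H\) is free.
\end{proof}

\section{The Absolute Galois Group of an Existentially Closed Field}\label{sec:galois}

If \(M\) is an \(\F_q[G]\)-module, then \(M^\vee:=\Hom(M,\F_q)\) is a profinite group on which \(G\) acts by continuous automorphisms.
By Pontryagin duality, every profinite abelian group of exponent \(q\) with such an action arises in this way.
Since \(\Hom(-,\F_q)\) is exact on \(\F_q\)-vector spaces,
\begin{equation}\label{eq:duality}
  H^2(G,M^\vee)\cong\Hom(H_2(G,M),\F_q).
\end{equation}

\begin{proposition}\label{prop:galois}
  Let \(K\) be an e.c. \(G\)-field.
  Then \(K\) is perfect, \(\Gal(K)\) is pronilpotent, and the primes dividing the order of \(\Gal(K)\) are exactly the elements of \(\cP(G)\).
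\end{proposition}

\begin{proof}
  An e.c. field has no proper algebraic \(G\)-field extension.
  The action extends to the perfect closure, so \(K\) is perfect.
  Put \(N:=\Gal(K)\), and let \(\Gamma_K\) be the group of pairs \((g,\widetilde g)\in G\times\Aut(\overline K)\) such that \(\widetilde g\) extends the action of \(g\).
  It is an extension of \(G\) by \(N\), and it acts continuously on \(N\) by conjugation.

  \begin{claim}
    If \(\Delta\leq\Gamma_K\) maps onto \(G\) and \(\Delta\cap N\) is closed, then \(N\subseteq\Delta\).
  \end{claim}

  Indeed, \(\Delta/(\Delta\cap N)\cong G\) acts on the fixed field of \(\Delta\cap N\), which must therefore be \(K\).

  Sylow subgroups of \(N\) for a given prime are conjugate in \(N\), so the normalizer in \(\Gamma_K\) of a Sylow subgroup maps onto \(G\).
  By the claim it contains \(N\).
  Hence \(N\) is pronilpotent.

  Suppose that \(q\) divides the order of \(N\).
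  Let \(N_0\) be the closed subgroup generated by the commutators and the \(q\)-th powers.
  Then \(N_0\neq N\) by pronilpotency.
  By the claim, the extension \(\Gamma_K/N_0\) of \(G\) by \(N/N_0\) does not split.
  Equation~\eqref{eq:duality} gives \(q\in\cP(G)\).

  Conversely, let \(q\in\cP(G)\).
  By \eqref{eq:duality} there is a non-split extension
  \[
    1\longrightarrow A\longrightarrow\Gamma\longrightarrow G\longrightarrow1,\quad A=M^\vee.
  \]
  Let \(\Omega\) be the disjoint union of the sets \(\Gamma/U\), where \(U\) ranges over the open subgroups of \(A\).
  Let \(\Gamma\) act on \(E:=K(x_\omega:\omega\in\Omega)\) by permuting the indeterminates and acting on \(K\) through \(G\).
  This action is faithful, and each element of \(E\) has an open stabilizer in \(A\).
  So \(E\) is Galois over \(L:=E^A\) with group \(A\) \cite[Section~1.3]{FJ}.
  The field \(L\) is a \(G\)-field extension of \(K\), and we embed it over \(K\) in an elementary extension \(K^*\).

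  Assume that \(q\) does not divide the order of \(N\).
  Then \(K\), and hence \(K^*\), has no irreducible polynomial of degree divisible by \(q\).
  Since \(E/L\) is a pro-\(q\) extension, we may regard \(E\) as a subfield of \(K^*\) containing \(L\).
  If \(\gamma\in\Gamma\) lifts \(g\in G\), then \(g\circ\gamma^{-1}:E\to K^*\) is an \(L\)-embedding.
  By normality it is an element of \(A\).
  Thus \(g(E)=E\) and \(g|_E\in A\gamma\).
  The homomorphism \(g\mapsto g|_E\) splits the extension, a contradiction.
\end{proof}

\begin{corollary}\label{cor:d}
  Let \(q\in\cP(G)\), and suppose that \(q=p\) or \(q=\min\cP(G)\).
  Every e.c. \(G\)-field \(K\) of characteristic \(p\) contains an element \(d\notin\Phi(K)\).
  Moreover, \(d\) satisfies a parameter-free existential formula \(\delta(z)\) such that
  \[
    G\TF\vdash\forall z\,\bigl(\delta(z)\rightarrow\forall y\;\Phi(y)\neq z\bigr).
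  \]
\end{corollary}

\begin{proof}
  By Proposition~\ref{prop:galois}, \(K\) has a cyclic extension of degree \(q\).
  If \(q=p\), it is an Artin--Schreier extension.
  Otherwise \(q=\min\cP(G)\).
  The degree \([K(\mu_q):K]\) divides \(q-1\) and has all its prime factors in \(\cP(G)\), so it is \(1\) and Kummer theory applies.
  This gives \(d\).
  As \(K\) is e.c., the formula \(\exists y\,\Phi(y)=d\) is inconsistent with \(G\TF\) and the diagram of \(K\).
  Compactness gives \(\delta\).
\end{proof}

Whenever \(\cP(G)\neq\emptyset\) is assumed below, \(q\) is a prime as in Corollary~\ref{cor:d}, chosen in terms of \(G\) and \(p\) alone.

\section{The Orbit Formula}\label{sec:orbits}

Let \(H\leq G\) be generated by a finite set \(S\).

\begin{definition}
  For \(n\)-tuples \(a\) and \(b\), the \emph{orbit formula} \(\omega_H(a,b;d)\) asserts that there are \(x=(x_0,\ldots,x_n)\), \(y\) and \(z\) with
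  \[
    \bigwedge_{s\in S}s(x)=x,\quad \ell_a(x)\ell_b(x)\neq0,\quad \Phi(y)=d\star\ell_a(x)^{-1},\quad \Phi(z)=\ell_b(x)^{-1}.
  \]
\end{definition}

\begin{proposition}\label{prop:orbit}
  Let \(F\) be an \(H\)-field of characteristic \(p\), let \(a,b\in F^n\), and let \(d\in\A(F)\).
  \begin{enumerate}[label=\textup{(\roman*)}]
    \item If \(d\notin\Phi(F)\) and \(F\models\omega_H(a,b;d)\), then \(b\notin Ha\).
    \item If \(b\notin Ha\) and \(\Stab_H(a)\) fixes \(d\), then \(\omega_H(a,b;d)\) holds in a regular \(H\)-field extension of \(F\).
  \end{enumerate}
\end{proposition}

\begin{proof}
  (i) Suppose that \(h(b)=a\) with \(h\in H\), and let \(x,y,z\) be witnesses.
  Since \(h\) fixes \(x\), we have \(\Phi(h(z))=\ell_a(x)^{-1}\).
  Hence \(\Phi(y)=d\star\Phi(h(z))\), and \(d\in\Phi(F)\).

  (ii) Let \(x\) be a tuple of indeterminates fixed by \(H\), and let \(I\) be the disjoint union of \(Ha\) and \(Hb\).
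  For \(h\in H\), put
  \[
    w_{h(a)}:=h(d)\star\ell_{h(a)}(x)^{-1},\quad w_{h(b)}:=\ell_{h(b)}(x)^{-1}.
  \]
  The hypothesis on \(\Stab_H(a)\) makes this well defined, and \(h(w_u)=w_{h(u)}\) for all \(u\in I\).
  So the rule \(h(Y_u):=Y_{h(u)}\) extends the action to the regular extension given by Lemma~\ref{lem:covers}.
  Take \(y:=Y_a\) and \(z:=Y_b\).
\end{proof}

\begin{theorem}\label{th:orbits}
  Suppose that \(\cP(G)\neq\emptyset\), and let \(H\leq G\) be finitely generated.
  For each \(n\), one parameter-free formula defines the relation \(b\in Ha\) on \(n\)-tuples in all e.c. \(G\)-fields of characteristic \(p\).
\end{theorem}

\begin{proof}
  Let \(K\) be such a field and let \(d\notin\Phi(K)\).
  By Proposition~\ref{prop:orbit} and Fact~\ref{fact:induction},
  \begin{equation}\label{eq:orbit}
    b\in Ha\quad\Longleftrightarrow\quad K\models\neg\omega_H(a,b;d)
  \end{equation}
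  whenever \(\Stab_H(a)\) fixes \(d\).
  This is automatic if \(d\) is a coordinate of \(a\).
  For arbitrary \(a\) and \(b\), the relation \(b\in Ha\) is therefore equivalent to
  \[
    \exists d\,\exists d'\,\Bigl(\forall y\;\Phi(y)\neq d\ \wedge\ \neg\omega_H\bigl((a,d),(b,d');d\bigr)\Bigr).\qedhere
  \]
\end{proof}

\section{Interpreting Arithmetic}\label{sec:arithmetic}

An element of infinite order gives a direct definition of the integers.

\begin{corollary}\label{cor:Z}
  Suppose that \(\cP(G)\neq\emptyset\) and that some \(\sigma\in G\) has infinite order.
  In every e.c. \(G\)-field \(K\) of characteristic zero, \(\Z\) is defined by a universal formula with one parameter.
  In particular, the complete theory of \(K\) is undecidable.
\end{corollary}

\begin{proof}
  By Fact~\ref{fact:induction}, \(K\) contains a solution \(a\) of \(\sigma(a)=a+1\).
  Every solution has orbit \(a+\Z\) and trivial stabilizer in \(\langle\sigma\rangle\).
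  Fix \(d\notin\Phi(K)\).
  By \eqref{eq:orbit},
  \[
    c\in\Z\quad\Longleftrightarrow\quad K\models\forall a\,\bigl(\sigma(a)=a+1\rightarrow\neg\omega_{\langle\sigma\rangle}(a,a+c;d)\bigr).
  \]
  Since \(d\) ranges over a definable set, arithmetic is interpreted without parameters.
\end{proof}

To reach second-order arithmetic, and to include torsion groups, we code arbitrary relations on an orbit.
For an \(n\)-tuple \(u\), put
\[
  \theta_n(u;x):\equiv\exists y\;\ell_u(x)\Phi(y)=1.
\]

\begin{lemma}\label{lem:coding}
  Let \(F\) be a \(G\)-field of characteristic \(p\), let \(d\in\A(F)\), and let \(X\subseteq F^n\).
  There are a \(G\)-field extension \(F'\) and a tuple \(x\) in \(F'\) such that
  \[
    X=\{u\in F^n:K\models\theta_n(u;x)\}
  \]
  for every \(G\)-field \(K\supseteq F'\) with \(d\notin\Phi(K)\).
\end{lemma}

\begin{proof}
  Apply Lemma~\ref{lem:covers} with \(w_u:=\ell_u(x)^{-1}\) for \(u\in X\) and \(w_u:=d\star\ell_u(x)^{-1}\) for \(u\in F^n\setminus X\).
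  By Fact~\ref{fact:induction} for the trivial subgroup, the resulting field lies in a \(G\)-field extension \(F'\) of \(F\).
  All the \(w_u\) belong to \(\Phi(K)\).
  For \(u\notin X\), this forces \(\ell_u(x)^{-1}\notin\Phi(K)\).
\end{proof}

\begin{theorem}\label{th:arithmetic}
  Suppose that \(G\) is not locally finite and that \(\cP(G)\neq\emptyset\).
  \begin{enumerate}[label=\textup{(\roman*)}]
    \item Every \(G\)-field has an e.c. extension which interprets second-order arithmetic.
    \item If \(G\) is finitely generated, then \(\Thec_p(G)\) is \(\Pi^1_1\)-hard for every \(p\).
  \end{enumerate}
\end{theorem}

\begin{proof}
  Fix an infinite subgroup \(H\) with a finite symmetric generating set \(S\), and put \(r:=|S|\).

  (i) Adjoin to the given field a family of indeterminates permuted regularly by \(G\), and pass to an e.c. extension \(K_0\).
  Then \(K_0\) contains an element \(a\) with infinite orbit \(O:=Ha\), and an element \(d\notin\Phi(K_0)\).
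  Apply Lemma~\ref{lem:coding} along a chain, once for each finitary relation on \(O\), and let \(K\) be an e.c. extension of the union.
  Since \(K_0\) is e.c., we still have \(d\notin\Phi(K)\).
  The countably infinite set \(O\) is definable in \(K\) by Theorem~\ref{th:orbits}, and every subset of \(O^n\) is cut out by an instance of \(\theta_n\).
  Choosing codes for a copy of \((\N,+,\cdot)\) on \(O\), we obtain an interpretation of full second-order arithmetic.

  (ii) We need to recognize the standard model in an arbitrary e.c. field.
  Let \(\bar x\) consist of parameters for two instances of \(\theta_3\) and one instance of \(\theta_2\).
  They define relations \(\oplus,\odot,\preceq\) on the orbit \(Ha\) of an element \(a\).
  By Theorem~\ref{th:orbits}, a formula \(\mathrm{St}(a,\bar x)\) expresses the following conditions.
  \begin{enumerate}[label=\textup{(\alph*)}]
    \item The structure \((Ha,\oplus,\odot,\preceq)\) is the non-negative part of a discretely ordered ring, with zero element \(a\).
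    \item For all \(u\in Ha\) and \(s\in S\), the inequality \(s(u)\preceq r\odot(u\oplus1)\) holds in this structure.
  \end{enumerate}
  Under (a), the standard elements form an initial segment containing \(a\).
  Under (b), this segment is closed under \(S\), so it is all of \(Ha\).
  Thus \(\mathrm{St}\) only allows copies of \(\N\).

  In the field \(K\) from (i), the formula \(\mathrm{St}\) is satisfied.
  Indeed, enumerate \(O\) as \(u_0=a,u_1,\ldots\) by breadth-first search, listing at step \(k\) the new elements among the \(s(u_k)\).
  Each \(s(u_k)\) then has index at most \(r(k+1)\).

  For an arithmetical formula \(\psi(X)\) with one set variable, let \(\psi^*\) be the following sentence: whenever \(\mathrm{St}(a,\bar x)\) holds, each subset of \(Ha\) cut out by an instance of \(\theta_1\) satisfies \(\psi\) in \((Ha,\oplus,\odot,\preceq)\).
  If \(\forall X\,\psi(X)\) is true, then \(\psi^*\in\Thec_p(G)\).
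  If it is false, then \(\psi^*\) fails in \(K\).
  This reduces the set of true \(\Pi^1_1\)-sentences to \(\Thec_p(G)\).
\end{proof}

\begin{corollary}\label{cor:noCompanion}
  If \(G\) is not locally finite and \(\cP(G)\neq\emptyset\), then \(G\TCF\) does not exist.
  This applies to every group with an infinite, finitely presented, non-free subgroup, such as \(\BS(m,n)\).
\end{corollary}

\begin{proof}
  The formula of Theorem~\ref{th:orbits} defines an infinite set in the field \(K\) above, and it defines a countable set in every e.c. extension of \(K\).
  So an \(\aleph_1\)-saturated elementary extension of \(K\) is not e.c.
  The last assertion follows from Lemma~\ref{lem:primes}.
\end{proof}

\section{Counter Machines and Difference Equations}\label{sec:equations}

\subsection{A counter graph}

By Minsky's theorem \cite[Chapter~14]{Minsky}, there is a two-counter machine for which halting on a given input is undecidable.
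We may assume that it empties both counters before halting.
We describe it by a piecewise affine function, as in \cite{Conway}.

Number the states \(0,\ldots,Q-1\), and code the configuration with state \(s\) and counter values \(k_1,k_2\) by \(QN+s\), where \(N=2^{k_1}3^{k_2}\).
One step changes the state and multiplies \(N\) by \(1,2,3,\frac12\) or \(\frac13\), in a way that depends only on \(s\) and \(N\bmod6\).
Put \(m:=6Q\), and let \(I\subseteq\{0,\ldots,m-1\}\) consist of the residues belonging to non-halting states.
One step of the machine is then given by a partial function on \(\Z\) of the form
\[
  f(mu+i)=\alpha_iu+\beta_i\quad(u\in\Z,\ i\in I),
\]
with integers \(\alpha_i\neq0\) and \(\beta_i\).
The halting configuration has a code \(n_*\) outside the domain of \(f\).
Below, \(n\) is the code of an initial configuration, and we say that \emph{\(n\) halts} if an iterate of \(f\) sends \(n\) to \(n_*\).

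We define a directed graph \(\mathcal C\).
Its vertices are the triples \((s,c_1,c_2)\), where \(c_1,c_2\in\Z\) and \(s\) is one of the \emph{labels} \(\circ\), \(*\), \(A_i\), \(B_i\) (\(i\in I\)).
Its edges come from the finite set \(J\) of \emph{moves} listed below.
A move applies to the vertices which have the source label and pass the test; it changes the label and translates \((c_1,c_2)\).
\[
  \begin{array}{l|l|l}
    \text{labels}  & \text{test}      & \text{translation} \\ \hline
    \circ\to A_i   & c_2=0            & (0,\beta_i)        \\
    A_i\to A_i     & \text{none}      & (-m,\alpha_i)      \\
    A_i\to B_i     & c_1=i            & (-i,0)             \\
    B_i\to B_i     & \text{none}      & (1,-1)             \\
    B_i\to\circ    & c_2=0            & (0,0)              \\
    \circ\to *     & c_1=n_*,\ c_2=0  & (-n_*,0)
  \end{array}
\]
Each move \(j\) is a partial injection \(\xi\mapsto j\xi\) of the set of vertices.
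Write \([k]:=(\circ,k,0)\) and \(\xi_*:=(*,0,0)\).

\begin{lemma}\label{lem:graph}
  The undirected connected component of \(\xi_*\) is a tree.
  If \(n\) halts, there is a directed path from \([n]\) to \(\xi_*\).
  Otherwise \([n]\) is not in the component of \(\xi_*\).
\end{lemma}

\begin{proof}
  The moves without a test partition the vertices labelled \(A_i\) or \(B_i\) into bi-infinite lines.
  Contract each line to a point.
  Each line then has at most one incoming and at most one outgoing edge.

  Consider the edge from \([k]\) to the line through \((A_i,k,\beta_i)\).
  If \(k\not\equiv i\pmod m\), this line has no outgoing edge, so it is a leaf; delete it.
  If \(k=mu+i\), the path continues through
  \[
    (A_i,i,f(k)),\quad (B_i,0,f(k)),\quad (B_i,f(k),0),\quad [f(k)].
  \]
  After the deletions, every vertex has at most one outgoing edge, and \(\xi_*\) has none.
  In such a graph the component of \(\xi_*\) is a tree, and it consists of the vertices whose forward path ends at \(\xi_*\).
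  Contracting lines and deleting leaves affect neither cycles nor connectivity.
  This proves the first and last assertions.

  If \(n\) halts, its iterates are positive.
  So the lines above are traversed in the forward direction, which gives a directed path in \(\mathcal C\).
\end{proof}

\subsection{Linearization}

Put \(\Lambda:=\Z[t_1^{\pm1},t_2^{\pm1}]\).
For each label \(s\), let \(V_s\) be a copy of \(\Lambda^2\otimes_\Lambda\Lambda^2\), and put \(V:=\bigoplus_sV_s\).
To the vertex \(\xi=(s,c_1,c_2)\) we attach
\[
  v_\xi:=(1,t_1^{c_1})\otimes(1,t_2^{c_2})\in V_s,
\]
and we abbreviate \(v_{\xi_*}\) to \(v_*\).
Let \(j\) be a move from \(s\) to \(s'\) with translation \((\tau_1,\tau_2)\).
Let \(U_j\subseteq V_s\) be the free submodule obtained by replacing the \(k\)-th tensor factor by \(\Lambda\cdot(1,t_k^c)\) for each test \(c_k=c\) of \(j\).
Let \(\phi_j:U_j\to V_{s'}\) be the restriction of
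\[
  \operatorname{diag}(1,t_1^{\tau_1})\otimes\operatorname{diag}(1,t_2^{\tau_2}).
\]
If \(j\) applies to \(\xi\), then \(v_\xi\in U_j\) and \(\phi_j(v_\xi)=v_{j\xi}\).
For a field \(k\supseteq k_0:=\F(t_1,t_2)\), we write \(V(k)\) and \(U_j(k)\) for the extensions of scalars.
The maps \(\phi_j\) are injective on \(U_j(k)\).

\begin{lemma}\label{lem:tests}
  The vectors \(v_\xi\in V(k)\) are linearly independent over \(\F\).
  If an \(\F\)-linear combination of them lies in \(U_j(k)\), then every \(\xi\) occurring in it belongs to the domain of \(j\).
  The same holds for \(\phi_j(U_j(k))\) and the range of \(j\).
\end{lemma}

\begin{proof}
  The \(V_s\)-component of such a combination has coordinates
  \[
    g(1,1),\quad g(1,t_2),\quad g(t_1,1),\quad g(t_1,t_2),
  \]
  where \(g\) is the Laurent polynomial over \(\F\) formed from the coefficients.
  The last coordinate gives independence.
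  The linear condition attached to a test \(c_1=c\) implies \(g(t_1,t_2)=t_1^cg(1,t_2)\), so only vertices with \(c_1=c\) occur.
  Tests on \(c_2\) are symmetric.
  The range of \(j\) and the space \(\phi_j(U_j(k))\) are described by tests in the same way.
\end{proof}

Solutions of linear equations will be placed in fields as follows.

\begin{lemma}\label{lem:symmetric}
  Let \(K\) be an \(H\)-field of characteristic \(p\), let \(k=\F(\bar t)\) be a rational function field, and let \(M\) be a \(k[H]\)-module.
  There is a purely transcendental \(H\)-field extension \(F/K\) which contains \(k\), fixed pointwise by \(H\), and contains \(M\) as a \(k[H]\)-submodule.
\end{lemma}

\begin{proof}
  Let \(H\) act on \(K(\bar t)\) fixing \(\bar t\), and act diagonally on \(K(\bar t)\otimes_kM\).
  Take the fraction field of the symmetric algebra of this \(K(\bar t)\)-vector space.
\end{proof}

\subsection{Groups containing a free subgroup}

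\begin{theorem}\label{th:free}
  Let \(G\) be finitely generated, with \(\cP(G)\neq\emptyset\) and with a non-abelian free subgroup.
  Then \(\Eq_p(G)\) is undecidable for every \(p\).
\end{theorem}

\begin{proof}
  Choose a free subgroup \(H\leq G\) with a basis \((h_j)_{j\in J}\).
  Fix an e.c. \(G\)-field \(K\) of characteristic \(p\), together with \(d\) and \(\delta\) as in Corollary~\ref{cor:d}.
  We write down an existential sentence \(\Sigma_n\).
  Its unknowns are \(d'\), non-zero elements \(t_1,t_2\) fixed by all \(h_j\), and the values of a \(\Lambda\)-linear map \(\iota\) on a basis of \(V\).
  Its conditions are
  \[
    \delta(d'),\quad h_j(\iota(u))=\iota(\phi_ju),\quad \omega_H\bigl(\iota(v_*),\iota(v_{[n]});d'\bigr),
  \]
  where \(j\in J\) and \(u\) runs through a basis of \(U_j\).
  The sentence is computable from \(n\).
  We show that \(\Sigma_n\in\Eq_p(G)\) if and only if \(n\) does not halt.

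  In any solution, \(h_j(\iota(v_\xi))=\iota(v_{j\xi})\) whenever \(j\) applies to \(\xi\).
  If \(n\) halts, then \(\iota(v_{[n]})\) and \(\iota(v_*)\) lie in one \(H\)-orbit.
  This contradicts Proposition~\ref{prop:orbit}(i).

  Suppose that \(n\) does not halt.
  Let \(M\) be the cokernel of
  \[
    \partial:\bigoplus_{j\in J}k_0[H]\otimes U_j(k_0)\longrightarrow k_0[H]\otimes V(k_0),\quad
    g\otimes u\longmapsto gh_j\otimes u-g\otimes\phi_ju,
  \]
  with tensor products over \(k_0\).
  The following is a linear form of Britton's lemma.

  \begin{claim}
    If \(h\otimes v_\xi=1\otimes v_\eta\) in \(M\), then the reduced word of \(h\), read from right to left, labels an undirected path from \(\xi\) to \(\eta\) in \(\mathcal C\).
  \end{claim}

  Write \(h\otimes v_\xi-1\otimes v_\eta=\partial c\).
  Regard \(c\) as a finitely supported function on the edges of the Cayley tree of \(H\), where the edge \((g,j)\) joins \(gh_j\) to \(g\).
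  If \(c=0\), then \(h=1\) and \(\xi=\eta\).
  Otherwise the support of \(c\) is a non-empty finite forest.
  Since the \(\phi_j\) are injective, \(\partial c\) has a non-zero component at each leaf of this forest.
  So the support is the geodesic from \(h\) to \(1\).
  Let \(h'\) be its second vertex, and compare the components at \(h\).
  If \(h=h'h_j\), then \(v_\xi\in U_j(k_0)\), and we put \(\xi':=j\xi\).
  If \(h=h'h_j^{-1}\), then \(v_\xi\in\phi_j(U_j(k_0))\), and we put \(\xi':=j^{-1}\xi\).
  In both cases \(\xi'\) is defined by Lemma~\ref{lem:tests}, and \(h'\otimes v_{\xi'}=1\otimes v_\eta\) in \(M\).
  The claim follows by induction on the length of \(h\).

  Let \(a\) and \(b\) be the images in \(M\) of \(1\otimes v_*\) and \(1\otimes v_{[n]}\).
  A reduced word labels a path without backtracking.
  Hence the claim and Lemma~\ref{lem:graph} give
  \[
    \Stab_H(a)=1,\quad b\notin Ha.
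  \]
  Embed \(M\) in an \(H\)-field \(F\supseteq K\) by Lemma~\ref{lem:symmetric}, and let \(\iota(v)\) be the image of \(1\otimes v\).
  The linear conditions hold in \(F\).
  By Proposition~\ref{prop:orbit}(ii), \(\omega_H(a,b;d)\) holds in a regular \(H\)-field extension of \(F\).
  By Fact~\ref{fact:induction}, all these conditions have a solution in \(K\) with \(d'=d\).
  Thus \(K\models\Sigma_n\).
\end{proof}

\subsection{Non-amenable groups}

In positive characteristic, Artin--Schreier covers detect membership in a submodule, and not only in an orbit.
This allows us to replace free subgroups by the following theorem of Bartholdi \cite{Bartholdi}; see also \cite{KL}.

\begin{fact}\label{fact:Bartholdi}
  Let \(G\) be non-amenable, let \(p\) be prime, and put \(R:=\F_p[G]\).
  For some \(\kappa\geq1\), there is an injective homomorphism of left \(R\)-modules \(R^{\kappa+1}\to R^\kappa\).
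\end{fact}

Iterating, every free module of finite rank embeds in \(P:=R^\kappa\).
So there are \(R\)-linear maps \(X_j\) (\(j\in J\)), \(Y\) and \(Z\) from \(P\) to \(P\) which are injective and whose images form a direct sum.
Let \(\varepsilon_1,\ldots,\varepsilon_\kappa\) be the standard basis of \(P\).

\begin{theorem}\label{th:nonamenable}
  Let \(G\) be finitely generated and non-amenable, and let \(p\in\cP(G)\).
  Then \(\Eq_p(G)\) is undecidable.
\end{theorem}

\begin{proof}
  Take \(q=p\), so that \(\Phi(y)=y^p-y\), and fix \(K\), \(d\), \(\delta\) as in Corollary~\ref{cor:d}.
  The unknowns of the sentence \(\Sigma_n\) are now \(d',y_1,\ldots,y_\kappa,z\), a \(G\)-fixed element \(x\), non-zero \(G\)-fixed elements \(t_1,t_2,\lambda\), and the values on basis vectors of an \(R\)-linear and \(\Lambda\)-linear map \(\iota\) on \(P\otimes_\Z V\).
  We require
  \begin{equation}\label{eq:linear}
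    \iota(X_j\pi\otimes u)=\lambda\,\iota(\pi\otimes\phi_ju),\quad
    \lambda\,\iota(Y\pi\otimes v_*)=\iota(\pi\otimes v_*)
  \end{equation}
  for \(j\in J\), \(\pi\in P\) and \(u\in U_j\).
  By linearity, finitely many of these equations imply the rest.
  Putting
  \[
    a_i:=\iota(\varepsilon_i\otimes v_{[n]}),\quad b:=\iota(Z\varepsilon_1\otimes v_*),
  \]
  we also require
  \begin{equation}\label{eq:AS}
    \delta(d'),\quad \Phi(y_i)=a_ix\quad(1\leq i\leq\kappa),\quad \Phi(z)=bx+d'.
  \end{equation}
  Again we show that \(\Sigma_n\in\Eq_p(G)\) if and only if \(n\) does not halt.

  Suppose that \(n\) halts, and let \(j_1,\ldots,j_l\) be the moves along a directed path from \([n]\) to \(\xi_*\).
  In any solution, \eqref{eq:linear} gives
  \[
    \iota\bigl(X_{j_1}\cdots X_{j_l}Y^lZ\varepsilon_1\otimes v_{[n]}\bigr)=\lambda^l\iota(Y^lZ\varepsilon_1\otimes v_*)=b.
  \]
  Hence \(b=\sum r_ia_i\) with \(r_i\in R\).
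  Since \(\Phi\) is \(R\)-linear and \(x\) is fixed, \(\Phi(z-\sum r_iy_i)=d'\).
  This contradicts \(\delta(d')\).

  Suppose that \(n\) does not halt.
  Put \(k:=k_0(\lambda)\), with \(\lambda\) an indeterminate; in the rest of the proof, tensor products are over \(\F_p\).
  Let \(M\) be the quotient of the \(k[G]\)-module \(P\otimes V(k)\) by the relations \eqref{eq:linear}, and let \(\iota\) be the quotient map.

  \begin{claim}
    If \(\iota(Z\pi\otimes v_*)=\iota(\pi'\otimes v_{[n]})\) with \(\pi,\pi'\in P\), then \(\pi=0\).
  \end{claim}

  There are \(\zeta_j\in P\otimes U_j(k)\) and \(\zeta_*\in P\otimes k\) such that
  \begin{equation}\label{eq:relation}
    Z\pi\otimes v_*-\pi'\otimes v_{[n]}
    =\sum_j\bigl((X_j\otimes1)\zeta_j-\lambda(1\otimes\phi_j)\zeta_j\bigr)+\bigl((\lambda Y-1)\zeta_*\bigr)v_*.
  \end{equation}
  Expand in Laurent series in \(\lambda\), writing \(\zeta_j=\sum_i\zeta_{j,i}\lambda^i\) with \(\zeta_{j,i}\in P\otimes U_j(k_0)\).
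  Let \(V':=\bigoplus_{s\neq*}V_s(k_0)\); it contains every \(U_j(k_0)\).
  Let \(W\) be the \(\F_p\)-span of the \(v_\xi\) with \(\xi\) reachable from \([n]\) by a directed path.
  Lemmas~\ref{lem:graph} and~\ref{lem:tests} give
  \[
    W\subseteq V',\quad \phi_j\bigl(W\cap U_j(k_0)\bigr)\subseteq W.
  \]

  We show by induction on \(i\) that \(\zeta_{j,i}\in P\otimes W\) for all \(j\).
  For \(i\ll0\) these coefficients vanish.
  If the assertion holds for \(i-1\), then \((1\otimes\phi_j)\zeta_{j,i-1}\in P\otimes W\).
  The \(P\otimes V'\)-component of the coefficient of \(\lambda^i\) in \eqref{eq:relation} then gives
  \[
    \sum_j(X_j\otimes1)\zeta_{j,i}\in P\otimes W.
  \]
  The map \((X_j)_j:P^J\to P\) remains injective after tensoring with \(V'/W\).
  So \(\zeta_{j,i}\in P\otimes W\), as required.

  It follows that the sum over \(j\) in \eqref{eq:relation} has no component with label \(*\).
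  Therefore \(Z\pi=(\lambda Y-1)\zeta_*\), and
  \[
    \zeta_*=-\sum_{i\geq0}(Y^iZ\pi)\lambda^i.
  \]
  But \(\zeta_*\in P_0\otimes k\) for a finite-dimensional subspace \(P_0\subseteq P\).
  Hence there is a non-trivial relation \(\sum c_iY^iZ\pi=0\) over \(\F_p\).
  Since \(Y\) and \(Z\) are injective with independent images, we obtain successively \(c_0\pi=0\), \(c_1\pi=0\), and so on.
  Thus \(\pi=0\), proving the claim.

  By the claim, the \(R\)-module \(D:=\sum Ra_i+Rb\) is the direct sum of \(\sum Ra_i\) and a free module with basis \(b\).
  So there is an \(R\)-linear map
  \[
    \chi:D\longrightarrow K,\quad \chi(a_i)=0,\quad \chi(b)=d.
  \]
  Embed \(M\) in a \(G\)-field \(F\supseteq K\) by Lemma~\ref{lem:symmetric}, and let \(x\) be an indeterminate fixed by \(G\).
  Put
  \[
    L:=F(x)[T_u:u\in D]\big/\bigl\langle T_{u+u'}-T_u-T_{u'},\ \Phi(T_u)-ux-\chi(u):u,u'\in D\bigr\rangle.
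  \]
  For \(u\neq0\), the function \(ux+\chi(u)\) has a simple pole at infinity, so it is not in \(\Phi(\overline F(x))\).
  Lemma~\ref{lem:covers}, applied to an \(\F_p\)-basis of \(D\), shows that \(L\) is a field.
  The rule \(g(T_u):=T_{g(u)}\) makes it a \(G\)-field extension of \(F\).
  The elements \(y_i:=T_{a_i}\), \(z:=T_b\) and \(d':=d\) satisfy \eqref{eq:AS}, so \(L\models\Sigma_n\).
\end{proof}

\section{Finitely Presented Groups}\label{sec:fp}

The decidable side of the dichotomy follows from known axiomatizations.
If \(G\) is finite or free of finite rank, then \(G\TCF\) exists and is given by geometric axiom schemes \cite{CH,Sjogren,BHKK,HK}.
These schemes are recursive, because the degree bounds used to express ideal membership and primality can be taken computable; see \cite{ST}.

\begin{proposition}\label{prop:decidable}
  If \(G\) is finite or free of finite rank, then \(\Eq(G)\), \(\Eq_p(G)\) and \(\Thec_p(G)\) are decidable.
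\end{proposition}

\begin{proof}
  Let \(G\) be free on \(\sigma_1,\ldots,\sigma_r\).
  After adding unknowns, a system of equations is given by an ideal of \(\Z[x^{(0)},\ldots,x^{(r)}]\), where the tuple \(x^{(i)}\) stands for \(\sigma_i(x^{(0)})\).
  Call a prime ideal \emph{balanced} if its contractions to the \(r+1\) blocks of variables coincide up to renaming.
  A solution gives a balanced prime containing the given ideal.
  Conversely, take a generic point of a balanced prime in an algebraically closed field.
  The isomorphisms between its blocks extend to automorphisms of that field, and so give a solution.
  For finite \(G\), use one block for each element of \(G\), and call a prime balanced if it is \(G\)-invariant.
  The same criterion holds.

  Minimal primes and contractions are computable in polynomial rings over \(\Z\) and over prime fields \cite{Seidenberg,GTZ}.
  If a minimal prime \(\mathfrak p\) of the given ideal is balanced, accept.
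  Otherwise enlarge each \(\mathfrak p\) by the copies of its contractions in all blocks, or by its \(G\)-translates, and repeat.
  The enlarged ideal properly contains \(\mathfrak p\), and it lies in every balanced prime above \(\mathfrak p\).
  The procedure terminates by Noetherianity and K\"onig's lemma.
  This decides \(\Eq(G)\); working over \(\F\) decides \(\Eq_p(G)\).

  Finally, \(G\TCF\) is recursively axiomatized and model complete.
  So a search through proofs converts any sentence into an equivalent universal sentence.
  A universal sentence belongs to \(\Thec_p(G)\) exactly when its negation is not in \(\Eq_p(G)\).
\end{proof}

\begin{theorem}\label{th:dichotomy}
  Let \(G\) be finitely presented, and let \(p\) be a prime or zero.
  If \(G\) is finite or free, then \(\Thec_p(G)\) is decidable.
  Otherwise \(\Thec_p(G)\) is \(\Pi^1_1\)-complete, and some e.c. \(G\)-field of characteristic \(p\) interprets second-order arithmetic.
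\end{theorem}

\begin{proof}
  In view of Proposition~\ref{prop:decidable}, Lemma~\ref{lem:primes} and Theorem~\ref{th:arithmetic}, only the upper bound remains.
  It is the usual one; compare \cite{HW}.
  Elementary substructures of e.c. fields are e.c., so it suffices to consider countable fields.
  A countable \(G\)-field is e.c. if and only if each existential formula over it is either true in it or refutable from \(G\TF\) and its diagram.
  This condition is arithmetical in the diagram, and satisfaction of a sentence is \(\Delta^1_1\) in the diagram.
  Quantifying over all diagrams shows that \(\Thec_p(G)\) is \(\Pi^1_1\).
\end{proof}

\begin{theorem}\label{th:equations}
  Let \(G\) be finitely presented and non-amenable.
  Then \(\Eq(G)\) is decidable if and only if \(G\) is free.
  If \(G\) has a non-abelian free subgroup, the same holds for each \(\Eq_p(G)\).
\end{theorem}

\begin{proof}
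  The free case is Proposition~\ref{prop:decidable}.
  Otherwise Lemma~\ref{lem:primes} gives a prime \(p\in\cP(G)\), and \(\Eq_p(G)\) is undecidable by Theorem~\ref{th:nonamenable}.
  Adding the equation \(p=0\) reduces \(\Eq_p(G)\) to \(\Eq(G)\).
  The last assertion follows from Theorem~\ref{th:free}.
\end{proof}

\begin{example}
  \begin{enumerate}[label=\textup{(\roman*)}]
    \item Theorem~\ref{th:dichotomy} gives \(\Pi^1_1\)-completeness for \(\Z^k\) with \(k\geq2\), for \(\Z\times C_2\), for all Baumslag--Solitar groups, and for Thompson's group \(F\).
    \item Solvability of equations is undecidable in every characteristic for \(\mathrm{SL}_k(\Z)\) with \(k\geq2\), for \(\BS(2,3)\), for Thompson's groups \(T\) and \(V\), for Higman's group, and for every non-elementary hyperbolic group which is not free.
          Each of these is finitely presented and has a non-abelian free subgroup.
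    \item A free Burnside group \(G\) of finite rank at least two and odd exponent at least \(665\) is non-amenable \cite{Adian}.
          Every prime \(p\) dividing the exponent lies in \(\cP(G)\), so \(\Eq_p(G)\) is undecidable by Theorem~\ref{th:nonamenable}.
  \end{enumerate}
\end{example}

\begin{example}[Two commuting automorphisms]
  For groups containing \(\langle\sigma,\tau\rangle\cong\Z^2\), the definition of \(\Z\) can be made explicit and parameter-free.
  Let \(K\) be an e.c. \(G\)-field of characteristic zero, and let \(c\in K\) be fixed by \(\sigma\) and \(\tau\).
  Then \(c\notin\Z\) if and only if the system
  \[
    \sigma(y)^2=y^2+1,\quad z^2=y^2+c,\quad \tau(y)=y,\quad \tau(z)=-z
  \]
  has a solution in \(K\).

  Indeed, if \(c\in\Z\), a solution has \(z=\pm\sigma^c(y)\).
  So \(\tau\) fixes \(z\), whence \(z=0\) and \(y^2=-c\), contradicting the first equation.
  If \(c\notin\Z\), adjoin an indeterminate \(x\) and square roots \(y_k\) of \(x+k\) and \(z_k\) of \(x+c+k\), for \(k\in\Z\).
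  These linear polynomials are distinct, so the extension is regular by Lemma~\ref{lem:covers}.
  Let \(\sigma\) send \(x\) to \(x+1\) and shift the indices, and let \(\tau\) fix \(x\) and the \(y_k\) and negate the \(z_k\).
  The two automorphisms commute, and \((y_0,z_0)\) is a solution.
  By Fact~\ref{fact:induction}, there is one in \(K\).
\end{example}

\end{document}
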